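# Efficient estimation in the stochastic block model at bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum likelihood estimator (MLE) in the stochastic block model is known to be asymptotically normal when the average degree grows faster than $\log n$. We prove local asymptotic normality, efficiency of the MLE and Wilks' theorem as soon as the degree exceeds a constant, for any fixed number of blocks and any positive connectivity matrix with distinct rows. We show that the MLE is asymptotically equivalent to the estimator that knows the labels if and only if the degree tends to infinity, however slowly. We also give a polynomial-time estimator that attains the efficiency bound. Following an idea of Ogden, we control the derivatives of the error in an approximate log-likelihood instead of requiring the error itself to vanish.

## 1. Problem and results

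### 1.1 The model

Fix $K\ge2$. The labels $Z_1,\dots,Z_n$ are independent with law $\pi$ on $[K]$. Given $Z$, each pair $\{i,j\}$ is an edge independently with probability $p_{Z_iZ_j}$. Only the graph $A$ is observed. Write
$$\pi_a=\frac{e^{\alpha_a}}{\sum_be^{\alpha_b}},\quad \sum_a\alpha_a=0,\qquad p_{ab}=\rho e^{\nu_{ab}},\quad \rho=\frac dn,$$
and $\theta=(\alpha,(\nu_{ab})_{a\le b})$. Here $d=d_n=o(n)$ is a known unit of scale, and the expected degrees are of order $d$.

The true parameter $\theta_0=(\alpha_0,\nu_0)$ is fixed, with proportions $\pi^0$ and probabilities $p^0=\rho S$. We assume that the rows of $S$ are distinct, that is,
$$\Delta=\min_{a\ne b}\tfrac12\sum_k\pi^0_k\big(\sqrt{S_{ak}}-\sqrt{S_{bk}}\big)^2>0 .$$

Let $f(z;\theta)$ be the joint probability of the labelling $z$ and the observed graph. The likelihood is $g(\theta)=\sum_zf(z;\theta)$. Put $\ell=\log g$, and let $\ell_c(\theta)=\log f(Z;\theta)$ be the complete-data log-likelihood.

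We fit $\theta$ in a linear space $V=V_1\times V_2$, with $\alpha\in V_1$ and $\nu\in V_2$, that contains $\theta_0$ and is invariant under permutations $\sigma$ of the labels. We assume that every element of $\Gamma=\{\sigma:\sigma\theta_0=\theta_0\}$ fixes $V$ pointwise. Without this assumption the Fisher information is singular. Two examples are:

- the unrestricted model, when $\theta_0$ has no label symmetry;
- the planted partition model, with uniform $\pi$ and unknown within-block and between-block probabilities.

An MLE is any $\hat\theta\in V$ with $\ell(\hat\theta)\ge\sup_V\ell-o_P(1)$. No compactness is imposed. The oracle estimator $\hat\theta^{\rm or}$ maximizes $\ell_c$ over $V$.

Let $\Lambda$ multiply $\alpha$ by $\sqrt n$ and $\nu$ by $\sqrt{nd}$. The normalized scores along $V$ are $s=\Lambda^{-1}\nabla\ell(\theta_0)$ and $s^c=\Lambda^{-1}\nabla\ell_c(\theta_0)$. Let $I_c=\lim\operatorname{Cov}(s^c)$ be the complete-data information.

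### 1.2 Previous results

Celisse, Daudin and Pierre [4] proved consistency results for dense graphs. Bickel, Choi, Chang and Zhang [3] proved that the MLE is asymptotically normal and equivalent to $\hat\theta^{\rm or}$ when $d/\log n\to\infty$. To my knowledge this is still the weakest condition known. Mariadassou and Tabouy [12] need the analogous condition for sampled networks. The argument of [3] rests on exact recovery of the labels, which is impossible when $d=o(\log n)$.

For $d\to\infty$ at any rate, Liu, Wang and Yue [11] recently obtained the optimal misclassification exponent for variational EM. For the connectivity matrix they prove a relative error $O_P(d^{-1/2})$, which they note is not meant as a sharp rate. The rate below is $(nd)^{-1/2}$.

For bounded $d$, Mossel, Neeman and Sly [13] gave consistent estimators for two symmetric blocks above the Kesten–Stigum threshold, and showed that none exist below it. See [1, §7.2] for extensions, and [6] for the Fisher information carried by cycle counts. Decelle, Krzakala, Moore and Zdeborová [5] proposed likelihood estimation by belief propagation, without a rigorous analysis. I know of no limit law or efficiency theorem for the MLE at bounded degree.

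### 1.3 New results

There is a constant $d_0$, depending only on $\theta_0$, for which the following hold.

**Theorem 1.** Let $d_n\ge d_0$ and $d_n\to d_\infty\in[d_0,\infty]$. There is a positive definite form $I$ on $V$, determined by $\theta_0$ and $d_\infty$, with $0\preceq I_c-I\preceq Ce^{-\Delta d_\infty/6}\,\mathrm{Id}$, such that:

(a) $s\Rightarrow N(0,I)$ and $\operatorname{Cov}(s)\to I$. Uniformly for bounded $h\in V$,
$$\ell(\theta_0+\Lambda^{-1}h)-\ell(\theta_0)=h\cdot s-\tfrac12h^{\mathsf T}Ih+o_P(1).$$

(b) After a permutation of the labels,
$$\Lambda(\hat\theta-\theta_0)=I^{-1}s+o_P(1)\Rightarrow N(0,I^{-1}).$$
Moreover $2\{\ell(\hat\theta)-\ell(\theta_0)\}\Rightarrow\chi^2_{\dim V}$.

Thus the MLE is efficient in the sense of Hájek and Le Cam.

**Theorem 2.** If $d_n\to\infty$, then $\Lambda(\hat\theta-\hat\theta^{\rm or})=o_P(1)$ after a permutation of the labels. If $d_n\to d_\infty\in(0,\infty)$ and $V_2$ contains a nonconstant matrix, then no $V$-valued estimator based on $A$ has this property.

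**Theorem 3.** In the setting of Theorem 1, suppose also that $d_n\le(\log n)^2$. There is an estimator $\tilde\theta$, computable with polynomially many real-number operations, such that $\Lambda(\tilde\theta-\hat\theta)=o_P(1)$ after a permutation of the labels.

Some lower bound on $d$ is necessary in Theorems 1 and 3, by [13]. I do not determine the smallest possible $d_0$.

### 1.4 Method

Ogden [14] observed that an approximate log-likelihood can give correct first-order inference even when its error diverges. It is enough that the errors in the score and in the information are small on their natural scales.

We apply this idea to $\ell-\ell_c$. We show that, up to a negligible term and a term that is asymptotically constant on local neighbourhoods, it equals $n\Phi(\theta)$, where three derivatives of $\Phi$ are $O(e^{-\Delta d/6})$. This bounds the error in the information. A contiguity argument of Le Cam [10] then gives the law of the score. Theorem 3 uses the idea again, by approximating the score on neighbourhoods of logarithmic radius.

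The derivative bounds combine a Peierls estimate, the exchange of independent samples on clusters as in disagreement percolation [2], and Cartier's root-of-unity formula for cumulants.

## 2. Notation and standard facts

"W.h.p." means with probability tending to one, and $n$ is always large. We choose small constants $\tau,\eta,\delta\in(0,1)$ in that order, and then a large $d_0$. The letters $C,c$ denote positive constants that do not depend on $n$ or $d$, unless stated otherwise. The letter $C_0$ denotes constants that also do not depend on $\tau,\eta,\delta$.

Let $\Theta_\eta=\{\theta:|\theta-\theta_0|_\infty\le\eta\}$, in the unrestricted parameter space. We require $\delta<\min_a\pi^0_a/3$, and $2\eta<|\sigma\theta_0-\theta_0|_\infty$ for all $\sigma\notin\Gamma$.

The first three facts below are elementary multinomial and binomial calculations. They hold in the unrestricted model and on $V$.

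- **(F1)** $I_c\succ0$, $s^c\Rightarrow N(0,I_c)$, and $s^c$ has bounded fourth moments. Also $\Lambda(\hat\theta^{\rm or}-\theta_0)=I_c^{-1}s^c+o_P(1)$.
- **(F2)** W.h.p., on $\Theta_\eta$ the matrix $-\Lambda^{-1}\nabla^2\ell_c\Lambda^{-1}$ is $C$-Lipschitz and has eigenvalues in $[c,C]$. At $\theta_0$ it converges in probability to $I_c$.
- **(F3)** The ratio $L^c(h)=f(Z;\theta_0+\Lambda^{-1}h)/f(Z;\theta_0)$ has bounded second moment and equals $\exp\{h\cdot s^c-\frac12h^{\mathsf T}I_ch+o_P(1)\}$.
- **(F4)** Suppose $d_\infty<\infty$ and fix $r$. The empirical distribution of the rooted, $Z$-labelled balls of radius $r$ converges in probability to that of the multitype Poisson Galton–Watson tree [7, Ch. 3].

For a labelling $z$, let $N_a(z)$ count the vertices with label $a$. For $a\le b$, let $O_{ab}(z)$ count the edges with end labels $\{a,b\}$. Put
$$D(z)=\{i:z_i\ne Z_i\},\qquad T(z)=\big(d\,(N(z)-N(Z)),\ O(z)-O(Z)\big).$$

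Connectivity always refers to the graph $A$. For a vertex set $B$, let $e(B)$ count the edges meeting $B$, let $e^\circ(B)$ count the edges inside $B$, and put $v(B)=d|B|+e(B)$. Let $z_B$ equal $z$ on $B$ and $Z$ elsewhere. Two properties are immediate:

- If $D(z)\subset B$, then $|T(z)|_1\le2v(B)$.
- *Additivity:* if no edge joins $D(z)\cap B$ to $D(z)\setminus B$, then $T(z)=T(z_B)+T(z_{B^c})$.

## 3. Clusters of wrong labels

Let $u_0=(-S\pi^0,\nu_0)$, $\mathcal U=\{u:|u-u_0|_\infty\le\tau\}$ and $\lambda=4(|\nu_0|_\infty+1)$. For a labelling $w$ with $D(w)\subset B$, define
$$W(B,w)=\exp\{\tfrac12u_0\cdot T(w)+5\tau v(B)+\lambda e^\circ(B)\}.$$
Set
$$W(B)=\sum_{\substack{D(w)\subset B\\|D(w)|\ge|B|/3}}W(B,w),\qquad R_m=\sum_{\substack{B\text{ connected}\\|B|=m}}W(B).$$
All sums over $m$ are restricted to $1\le m\le2\delta n$. Put $\varepsilon=e^{-\Delta d/6}$ and
$$\mathcal G=\Big\{|N(Z)/n-\pi^0|_1\le\delta,\ \ \sum_mR_m\le\varepsilon n\Big\}.$$

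**Lemma 1.** If $|N(Z)/n-\pi^0|_1\le\delta$, then $E[R_m\mid Z]\le ne^{-\Delta dm/5}$ for $m\le2\delta n$. The event $\mathcal G$ holds w.h.p.

*Proof.* Condition on $Z$. Fix $B$ of size $m$, an admissible $w$, and a tree $t$ on $B$. We bound $E[W(B,w)1\{t\subset A\}]$, which factorizes over vertex pairs.

A pair with $i\in B$ and $j\notin B$ contributes at most
$$\exp\Big\{\rho\Big(e^{5\tau}\sqrt{S_{w_iZ_j}S_{Z_iZ_j}}-S_{Z_iZ_j}\Big)\Big\}.$$
The nonrandom factor belonging to $i$ is
$$\exp\{-\tfrac d2[(S\pi^0)_{w_i}-(S\pi^0)_{Z_i}]+5\tau d\}.$$
The product of all these factors for one $i$ is at most
$$\exp\Big\{-\frac d2\sum_k\pi^0_k\big(\sqrt{S_{w_ik}}-\sqrt{S_{Z_ik}}\big)^2+C_0(\tau+\delta)d\Big\}.$$

Each edge of $t$ contributes at most $C_0\rho$. The other pairs inside $B$ contribute at most $\exp(C_0\rho m^2)\le\exp(2C_0\delta dm)$ in total. Since $|D(w)|\ge m/3$, for small $\tau$ and $\delta$ the expectation is at most $(C_0\rho)^{m-1}e^{-\Delta dm/4}$.

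There are at most $\binom nmm^{m-2}K^m\le(eKn)^m$ triples $(B,t,w)$. So $E[R_m\mid Z]\le n(Cd)^me^{-\Delta dm/4}$, which gives the first claim for large $d_0$.

If $d\to\infty$, the second claim follows from Markov's inequality. Suppose $d_\infty<\infty$, fix $m$, and let constants depend on $m$ and $d_\infty$. Write $R_m=\sum_BX_B$, where
$$X_B=W(B)1\{B\text{ connected}\}\le C\exp(Ce(B)).$$
If $B$ and $B'$ are disjoint, the event $\mathcal E$ that no edge joins them has probability $1-O(1/n)$. Given $\mathcal E$, the variables $X_B$ and $X_{B'}$ are independent. Hence
$$E[X_BX_{B'}1_{\mathcal E}]\le(1+O(1/n))\,EX_B\,EX_{B'}.$$
In every other contribution to $ER_m^2$, the set $B\cup B'$ is connected and has at most $2m$ vertices. The same tree count bounds the total of these by $O(n)$. So $\operatorname{Var}(R_m\mid Z)=O(n)$.

Thus, for each fixed $m_0$, w.h.p. $\sum_{m\le m_0}R_m\le3ne^{-\Delta d/5}\le\varepsilon n/2$. Apply Markov's inequality to the remaining terms and let $m_0\to\infty$. ∎

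Let $\Omega$ be the set of labellings $z$ for which every component of $D(z)$ has at most $\delta n$ vertices. For fixed $(Z,A)$, define
$$F(u)=\frac1n\log\sum_{z\in\Omega}e^{u\cdot T(z)},\qquad \mu_u(z)=e^{u\cdot T(z)-nF(u)}\quad(z\in\Omega).$$
We write $\mu_u[\cdot]$ for expectation, and $\mu_u^H$ for $\mu_u$ conditioned on $D(z)\subset H$.

Say that $w$ *occurs in* $z$ if $w=z_B$ for some union $B$ of components of $D(z)$. Resetting $B$ to the true labels is injective on this event, and it divides the weight by $e^{u\cdot T(w)}$. So for $u\in\mathcal U$, any $H$, and any $B\supset D(w)$,
$$\mu^H_u(w\text{ occurs})\le\min\{1,e^{u\cdot T(w)}\}\le e^{u\cdot T(w)/2}\le W(B,w)e^{-4\tau v(B)}.\tag{1}$$

Take $k\le3$ independent samples $z^1,\dots,z^k$, each from some $\mu_u^H$. Call the components of $\bigcup_jD(z^j)$ *clusters*.

**Lemma 2.** For $u\in\mathcal U$ and connected $B$,
$$P(B\text{ is a cluster})\le3W(B)e^{-4\tau v(B)},$$
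$$P(\text{some cluster has more than }2\delta n\text{ vertices})\le3e^{-4\tau\delta n}\sum_{m>\delta n}R_m .$$
On $\mathcal G$, it follows that $E\sum_{\text{clusters }B}v(B)^3\le C\varepsilon n$. Here $P$ and $E$ refer only to the samples.

*Proof.* If $B$ is a cluster, some $z^j_B$ has at least $|B|/3$ wrong labels and occurs in $z^j$. Apply (1).

Inside a cluster with more than $2\delta n$ vertices, add components of the sets $D(z^j)$ one at a time, keeping their union connected. This produces a connected set $B$ with $\delta n<|B|\le2\delta n$. The components taken from one of the samples cover at least a third of $B$, so (1) applies again.

The last claim follows from $v^3e^{-4\tau v}\le C$. On the event that there is a large cluster, use the trivial bound $\sum_Bv(B)^3\le Cn^6$. ∎

**Lemma 3.** (a) On $\mathcal G$, the function $F$ and its derivatives up to order three are bounded by $C\varepsilon$ on $\mathcal U$.

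(b) If $d_\infty<\infty$, then $\nabla F$ and $\nabla^2F$ converge in probability to deterministic limits, uniformly on $|u-u_0|_\infty\le\tau/2$.

*Proof.* (a) By additivity and $\log(1+x)\le\sqrt x$,
$$0\le nF(u)\le\sum_w\log(1+e^{u\cdot T(w)})\le\sum_mR_m,$$
where $w$ ranges over the labellings in $\Omega$ with $D(w)$ nonempty and connected.

Let $\varphi=t\cdot T$ with $|t|_\infty\le1$. The $k$th derivative of $nF$ in direction $t$ is the cumulant $\kappa_k(\varphi)$ under $\mu_u$. For $k\le3$ and $\omega=e^{2\pi\mathrm i/k}$, direct expansion and additivity give
$$k\,\kappa_k(\varphi)=E\Big(\sum_{j=1}^k\omega^j\varphi(z^j)\Big)^k=E\Big(\sum_{\text{clusters }B}Y_B\Big)^k,\qquad Y_B=\sum_j\omega^j\varphi(z^j_B).$$

Now permute the samples cyclically on one cluster $B$. This preserves $\Omega^k$, the product weight and the family of clusters. It multiplies $Y_B$ by $\omega^{\pm1}$ and leaves the other $Y_{B'}$ unchanged. So, given the clusters, every monomial of degree $k$ that involves two different clusters has mean zero. By Lemma 2,
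$$|\kappa_k(\varphi)|\le E\sum_B|Y_B|^k\le C\varepsilon n.\tag{2}$$
Polarization proves (a). The same proof gives (2) for $\varphi(z)=|D(z)|$.

(b) Write $T=\sum_iT_i$, where $T_i$ is the contribution of vertex $i$ and of half of each edge at $i$. Let $H_i$ be the ball of radius $r$ about $i$. Take $z^1\sim\mu_u$ and $z^2\sim\mu_u^{H_i}$, and let $j$ be $i$ or a neighbour of $i$.

Consider the event that every cluster meeting $\{i,j\}$ has at most $r$ vertices. These clusters then lie in $H_i$, and exchanging the samples on them is a measure-preserving involution of the event. So the two laws of $(z_i,z_j)$ differ in total variation by at most the probability that a larger cluster meets $\{i,j\}$.

Sum over $i$ and $j$. Each set $B$ receives total weight at most $2v(B)$, so Lemma 2 gives
$$\Big|\nabla F(u)-\frac1n\sum_i\mu_u^{H_i}[T_i]\Big|\le\frac Cn\sum_{m>r}R_m.$$
By Lemma 1, the right side tends to zero in probability as $n\to\infty$ and then $r\to\infty$.

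When $|H_i|\le\delta n$, the quantity $\mu_u^{H_i}[T_i]$ is a function of the labelled ball of radius $r+1$, continuous in $d$. It is always bounded by $2d+\deg(i)$, which is uniformly integrable. By (F4), its average converges to a constant. Hence $\nabla F(u)$ converges to a constant for each $u$. The bounds in (a) make this convergence uniform, and difference quotients extend it to $\nabla^2F$. ∎

## 4. Expansion of the likelihood

### 4.1 Labellings near the truth

Let
$$G(\theta)=\sum_{|D(z)|\le\delta n}f(z;\theta).$$
Put $M_{ab}=-\rho^{-1}\log(1-p_{ab})=e^{\nu_{ab}}+O(\rho)$ and $\beta=\nu+\rho M$. Write $M[y]=y^{\mathsf T}My$. Then $\log f(z;\theta)=e([n])\log\rho+Q(\theta;N(z),O(z))$, where
$$Q(\theta;N,O)=N\cdot\log\pi+\beta\cdot O-\frac\rho2\Big(M[N]-\sum_aM_{aa}N_a\Big).$$

The quadratic term couples all the vertices, so we linearize it. Define
$$u(\theta,N)=\Big(\frac{\log\pi}d-\frac{MN}n+\frac{(M_{aa})_a}{2n},\ \beta\Big).$$
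For every $N\in\mathbb R^K$, completing the square gives
$$\log\frac{f(z;\theta)}{f(Z;\theta)}=u(\theta,N)\cdot T(z)+\frac\rho2M[N-N(Z)]-\frac\rho2M[N(z)-N].\tag{3}$$

Work on $\mathcal G$, with $\theta\in\Theta_\eta$ and $|N-N(Z)|_1\le2\delta n$. By the choice of constants,
$$|u(\theta,N)-u_0|_\infty\le C_0(\eta+\delta+1/d+\rho)\le\tau/2 .$$
Let $\nabla_1$ denote the gradient in the first $K$ coordinates of $u$. By Lemma 3(a), the map
$$N\mapsto\mu_{u(\theta,N)}[N(z)]=N(Z)+\frac nd\nabla_1F(u(\theta,N))\tag{4}$$
sends the ball $|N-N(Z)|_1\le2\delta n$ into itself, with Lipschitz constant $C\varepsilon/d\le1/2$. Let $\bar N=N(Z)+nx$ be its fixed point, and put
$$\bar u=u(\theta,\bar N),\qquad\Phi(\theta)=F(\bar u)+\frac d2M[x],\qquad\ell^*=\ell_c+n\Phi.$$

**Proposition 4.** On $\mathcal G$, uniformly on $\Theta_\eta$,
$$\log G(\theta)=\ell^*(\theta)+\psi(\theta)+o(1),$$
where $\psi$ is bounded by $C$ and is $C$-Lipschitz. The function $\Phi$ and its first three derivatives are bounded by $C\varepsilon$, and
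$$\nabla\ell^*(\theta)=(\nabla_\theta Q)\big(\theta;\bar N,\mu_{\bar u}[O(z)]\big).\tag{5}$$
Moreover, $\nabla^2\Phi(\theta_0)$ converges in probability to a constant.

*Proof.* Implicit differentiation of (4) shows that $x$ and its first two derivatives are $O(\varepsilon/d)$. The expression defining $\Phi$ is stationary in $x$, because its $x$-gradient is $-M\nabla_1F+dMx=0$. Hence
$$\nabla\Phi=\nabla F(\bar u)\cdot\partial_\theta u(\theta,\bar N)+\frac d2(\partial_\theta M)[x].$$
Substituting $n\nabla F(\bar u)=\mu_{\bar u}[T]$ gives (5). Differentiating twice more gives the derivative bounds.

If $d_\infty=\infty$, then $\nabla^2\Phi\to0$. Otherwise, by Lemma 3(b), the contractions (4), written in the variable $x$, converge uniformly. So $x$ converges to a constant. The matrix $\nabla^2\Phi(\theta_0)$ is a continuous expression in $x$, $N(Z)/n$, $\nabla F(\bar u)$, $\nabla^2F(\bar u)$ and convergent deterministic quantities. It therefore converges too.

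It remains to prove the expansion. Put $\xi=d(N(z)-\bar N)/\sqrt n$, which is centred under $\mu_{\bar u}$. By (3),
$$G(\theta)=e^{\ell^*(\theta)}\,\mu_{\bar u}\big[e^{-M[\xi]/(2d)}1\{|D(z)|\le\delta n\}\big].\tag{6}$$
Let $\Sigma=\nabla_1^2F(\bar u)$. For $|t|_\infty\le\tau\sqrt n/2$, Taylor's theorem and Lemma 3(a) give
$$\log\mu_{\bar u}[e^{t\cdot\xi}]=\tfrac12t^{\mathsf T}\Sigma t+O(|t|^3/\sqrt n),\qquad\log\mu_{\bar u}[e^{t\cdot\xi}]\le C\varepsilon|t|^2.\tag{7}$$

Let $M_*$ be an upper bound for $\sum_{a,b}|M_{ab}|$ on $\Theta_\eta$. On $\{|D(z)|\le\delta n\}$ we have $|\xi|_\infty\le3\delta d\sqrt n$. For $y\le3\delta d\sqrt n$, apply Chernoff's bound to each coordinate with $|t|=4M_*y/d$. This is permitted if $\delta\le\tau/(24M_*)$. For large $d_0$ we obtain, for all $y\ge0$,
$$\mu_{\bar u}\big(|\xi|_\infty>y,\ |D(z)|\le\delta n\big)\le2Ke^{-2M_*y^2/d}.$$
So the integrand in (6) has bounded second moment. Also $\mu_{\bar u}(|D(z)|>\delta n)=O(1/n)$, by (2) and Chebyshev's inequality.

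Take any sequence of data in $\mathcal G$ and parameters in $\Theta_\eta$. Pass to a subsequence along which $\Sigma$ and $M/d$ converge. By (7), $\xi$ converges in law to a centred Gaussian with the limiting covariance. By uniform integrability, the expectation in (6) is
$$\det(\mathrm{Id}+\Sigma M/d)^{-1/2}+o(1).$$
The sequence was arbitrary, so this holds uniformly. Set $\psi=-\frac12\log\det(\mathrm{Id}+\Sigma M/d)$. It is bounded and Lipschitz by Lemma 3(a). ∎

### 4.2 All other labellings and parameters

**Lemma 5.** There is $c_1>0$ such that, w.h.p., the following holds for all $z$ and $p$. If
$$P(A\mid z,p)\ge e^{-c_1nd}P(A\mid Z,p^0),$$
then some permutation $\sigma$ satisfies $|D(\sigma z)|\le\delta n/2$ and $|\sigma\nu-\nu_0|_\infty\le\eta$.

*Proof.* Round each entry of $p$ to a multiple $p'$ of $n^{-2}$ in the interval $[(1-n^{-2})p,\ (1-n^{-2})p+n^{-2}]$. Then $P(A\mid z,p')\ge\frac12P(A\mid z,p)$ and $|\sqrt{p'}-\sqrt p|\le1/n$. Put
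$$\mathcal H(z,p)=\sum_{i<j}\Big(\sqrt{p_{z_iz_j}}-\sqrt{p^0_{Z_iZ_j}}\Big)^2.$$
Given $Z$, the square root of $P(A\mid z,p')/P(A\mid Z,p^0)$ has mean at most $e^{-\mathcal H(z,p')/2}$.

Apply Markov's inequality and a union bound over at most $K^n(n^2+1)^{K^2}$ pairs $(z,p')$. If $c_1d_0\ge2\log K$, then w.h.p. the hypothesis implies $\mathcal H(z,p')\le3c_1nd$. Hence it implies $\mathcal H(z,p)\le7c_1nd$.

Call $(a,b)$ *heavy* if at least $\delta n/(2K^2)$ vertices have $z_i=a$ and $Z_i=b$. For any heavy $(a,b)$ and $(a',b')$, possibly equal, the bound on $\mathcal H$ gives
$$\big|\sqrt{p_{aa'}/\rho}-\sqrt{S_{bb'}}\big|\le C_0\sqrt{c_1}/\delta.\tag{8}$$
Every $b$ belongs to a heavy pair. For small $c_1$, no $a$ belongs to two heavy pairs, since (8) would then contradict the separation of the rows of $S$. So the heavy pairs define a permutation. The other pairs contain at most $\delta n/2$ vertices, and (8) gives the bound on $\nu$. ∎

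Let $f_0=f(Z;\theta_0)$. We claim that w.h.p., uniformly over all $\theta$,
$$g(\theta)=\sum_\sigma G(\sigma\theta)\,1\{\sigma\theta\in\Theta_\eta\}+O(e^{-cn})f_0.\tag{9}$$

The sets $\{z:|D(\sigma z)|\le\delta n\}$ are disjoint, so the sum in (9) is at most $g(\theta)$. The labellings that fail the hypothesis of Lemma 5 contribute at most $e^{-c_1nd}P(A\mid Z,p^0)\le e^{-n}f_0$ in total.

Every other omitted term belongs to some $G(\sigma\theta)$, where $\sigma\theta=(\alpha',\nu')$ has $|\nu'-\nu_0|_\infty\le\eta$ and $|\alpha'-\alpha_0|_\infty>\eta$. If $|D(z)|\le\delta n$, the vector $q=N(z)/n$ satisfies $|q-\pi^0|_1\le3\delta$. For $\delta$ small in terms of $\eta$, Pinsker's inequality gives
$$\frac1n\sum_i\log\frac{\pi'_{z_i}}{\pi^0_{z_i}}=\mathrm{KL}(q\|\pi^0)-\mathrm{KL}(q\|\pi')\le-c .$$
So $G(\alpha',\nu')\le e^{-cn}G(\alpha_0,\nu')$. By Proposition 4, (F1) and (F2), we have $G(\alpha_0,\nu')\le e^{C\varepsilon n+O_P(1)}f_0$. This proves (9) for large $d_0$.

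## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** By (F2) and Proposition 4, w.h.p. the matrix
$$J(\theta)=-\Lambda^{-1}\nabla^2\ell^*(\theta)\Lambda^{-1}$$
is $C$-Lipschitz on $\Theta_\eta$ and has eigenvalues in $[c,C]$. Also $J(\theta_0)$ converges in probability to a constant. Let $I$ be the restriction of this limit to $V$. Then $I\succ0$ and $\|I-I_c\|\le Ce^{-\Delta d_\infty/6}$.

For $\theta\in V\cap\Theta_\eta$, formula (9) reads $g(\theta)=|\Gamma|G(\theta)+O(e^{-cn})f_0$. Note that $G(\theta_0)\ge f_0$. Let $Y$ be the projection of $\Lambda^{-1}\nabla\ell^*(\theta_0)$ on $V$. Then, uniformly for bounded $h\in V$,
$$L(h):=\frac{g(\theta_0+\Lambda^{-1}h)}{g(\theta_0)}=\exp\{h\cdot Y-\tfrac12h^{\mathsf T}Ih+o_P(1)\}+o_P(1).\tag{10}$$

*The law of $Y$.* Since $EL(\pm h)=1$, formula (10) shows that $Y$ is tight. Since $L(h)=E[L^c(h)\mid A]$, (F3) shows that $L(h)$ is uniformly integrable. So every subsequential limit $Y_\infty$ satisfies $Ee^{h\cdot Y_\infty}=e^{h^{\mathsf T}Ih/2}$ for all $h\in V$. Hence $Y\Rightarrow N(0,I)$.

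*The true score.* We have $s=E[s^c\mid A]$. By Jensen's inequality, (F1) and (F3), as $t\to0$,
$$\limsup_nE|L(th)-1-th\cdot s|\le\lim_nE|L^c(th)-1-th\cdot s^c|=O(t^2).$$
Divide by $t$, use (10), and let $t\to0$. This gives $s-Y=o_P(1)$. The fourth moments of $s$ are bounded, so $\operatorname{Cov}(s)\to I$ and
$$\operatorname{Cov}(s^c-s)\to I_c-I\succeq0.\tag{11}$$
Together with (10), this proves (a).

*The MLE.* W.h.p. $g(\hat\theta)\ge g(\theta_0)/2\ge f_0/2$. By (9), we may relabel so that $\hat\theta\in V\cap\Theta_\eta$. Put $\hat h=\Lambda(\hat\theta-\theta_0)$. Then (9), Proposition 4 and the lower bound on $J$ give
$$-\log2\le\ell(\hat\theta)-\ell(\theta_0)\le\hat h\cdot Y-c|\hat h|^2+C.$$
So $\hat h=O_P(1)$. The uniform expansion in (a) now gives $\hat h=I^{-1}s+o_P(1)$ and $2\{\ell(\hat\theta)-\ell(\theta_0)\}=s^{\mathsf T}I^{-1}s+o_P(1)$. ∎

**Proof of Theorem 2.** If $d\to\infty$, then $I=I_c$. By (11), the score error $s-s^c$ tends to zero in $L^2$. The first claim follows from Theorem 1(b) and (F1).

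Now let $0<d_\infty<\infty$, and let constants depend on $d_\infty$. Choose a direction $h\in\{0\}\times V_2$ whose matrix is nonconstant. By symmetry of the matrix, $h_{ak}\ne h_{bk}$ for some $a,b,k$. Up to a function of $N(Z)$,
$$h\cdot s^c=\frac1{\sqrt{nd}}\sum_{\text{edges }ij}\frac{h_{Z_iZ_j}}{1-p^0_{Z_iZ_j}}.$$

Given $A$, orient the isolated edges at random. Match them to the isolated vertices by a uniformly random matching of maximum size. This gives disjoint triples $(i,j,l)$, where $(i,j)$ is an isolated edge and $l$ is an isolated vertex.

Condition on $A$, on the triples, on each unordered pair $\{Z_i,Z_l\}$, and on all other labels. Then $N(Z)$ is fixed, so the remaining binary choices are independent. Their odds are bounded above and below. Each triple with $Z_j=k$ and $\{Z_i,Z_l\}=\{a,b\}$ therefore contributes at least $c/n$ to the conditional variance of $h\cdot s^c$.

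By (F4), w.h.p. there are at least $cn$ isolated vertices labelled $b$ and at least $cn$ isolated edges labelled $\{a,k\}$. Any such vertex and edge are matched with probability at least $1/n$. So the expected number of contributing triples is at least a constant times $n$, and
$$\liminf_nE\operatorname{Var}(h\cdot s^c\mid A)>0.\tag{12}$$

Suppose some estimator were equivalent to $\hat\theta^{\rm or}$. The relabelled estimator is w.h.p. the member of its orbit nearest to $\theta_0$, which is a function of $A$. By (F1), $h\cdot s^c$ would be within $o_P(1)$ of a function of $A$. Its values at two conditionally independent copies of $Z$ given $A$ would then differ by $o_P(1)$. By the fourth-moment bound, the difference would tend to zero in $L^2$. This contradicts (12). ∎

## 6. Proof of Theorem 3

We approximate the score (5) by local computations, in the spirit of the belief propagation method of [5]. All statements in this section hold w.h.p.

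**Step 1: a rough start.** This is a standard spectral step; compare [11]. Delete the edges at vertices of degree above $d^{3/2}$, and call the result $A'$.

We use the following theorem of Le, Levina and Vershynin [9, Theorem 2.1 and the remark after it]. Let $d_*=n\max p^0_{ab}$. W.h.p. at most $10n/d_*$ vertices have degree above $2d_*$. If edges at any such set of vertices are removed, leaving maximum degree $d'$, then $\|A'-E[A\mid Z]\|\le C(\sqrt{d_*}+\sqrt{d'})$.

Let $P=(p^0_{Z_iZ_j})_{i,j}$, and let $\hat P$ be the best rank-$K$ approximation of $A'$. The theorem gives $\|\hat P-P\|_F^2\le Cd^{3/2}$. Try all choices of $K$ rows of $\hat P$ as centres. This solves the $K$-means problem within a factor of two, so the matrix of assigned centres is also within squared distance $Cd^{3/2}$ of $P$.

Distinct rows of $P$ are at squared distance at least $cd^2/n$. So all but $Cn/\sqrt d$ vertices have a centre within less than half this separation of their true row. After relabelling, the resulting labelling $z^\circ$ satisfies $|D(z^\circ)|\le Cn/\sqrt d$.

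Chernoff's inequality and a union bound give $e(B)\le Cd|B|+n$ for all $B$. Hence $|O(z^\circ)-O(Z)|_1\le Cn\sqrt d$. Let $\theta^\circ$ be given by the empirical block proportions and edge frequencies under $z^\circ$. Then
$$|\theta^\circ-\theta_0|_\infty\le C/\sqrt d,\qquad f(z^\circ;\theta^\circ)\ge e^{-Cn\sqrt d}f_0.$$

**Step 2: local improvement.** Starting from $z^\circ$, change one label whenever this more than doubles $f(z;\theta^\circ)$. After polynomially many steps the process stops at some $\hat z$.

Every labelling visited satisfies the hypothesis of Lemma 5, with the edge probabilities of $\theta^\circ$. A single change cannot pass from one set $\{z:|D(\sigma z)|\le\delta n/2\}$ to another. So $|D(\hat z)|\le\delta n/2$.

For $i\in D(\hat z)$, let $\hat z^i$ be $\hat z$ with label $i$ corrected. Put $u^\circ=u(\theta^\circ,N(Z))\in\mathcal U$. The stopping rule and (3) give
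$$u^\circ\cdot(T(\hat z)-T(\hat z^i))\ge-1-C_0\delta d.$$
Sum this over a union $B$ of components of $D(\hat z)$. The sum of the vectors $T(\hat z)-T(\hat z^i)$ differs from $T(\hat z_B)$ only in the edge coordinates, by at most $4e^\circ(B)$ in $\ell^1$ norm. We may assume $1/d+C_0\delta\le\tau$. Then, for every $u\in\mathcal U$,
$$u\cdot T(\hat z_B)\ge-5\tau v(B)-\lambda e^\circ(B).\tag{13}$$

**Step 3: local expectations.** Let $r=\lceil(\log n)/\sqrt d\,\rceil$, and let $H_i$ be the ball of radius $r$ about $i$. Since $d_0\le d\le(\log n)^2$, we have $(Cd)^{4r+2}=o(n)$.

A ball with two independent cycles contains a connected subgraph with $k\le4r+1$ vertices and $k+1$ edges. The expected number of such subgraphs is at most $(Cd)^{4r+2}/n\to0$. Comparison with a branching process gives $E|H_i|^2\le(Cd)^{2r}$. So every $H_i$ contains at most one cycle and at most $\delta n/2$ vertices.

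Let $\hat\mu^i_u$ be the law proportional to $\exp\{u\cdot(dN(z),O(z))\}$ on the labellings that equal $\hat z$ outside $H_i$. It does not involve $Z$. Its vertex and edge marginals can be computed exactly by dynamic programming.

Write $(N,O)(z)=\sum_it_i(z)$, where $t_i$ counts vertex $i$ and half of each edge at $i$. Define $(\hat N,\hat O)(u)=\sum_i\hat\mu^i_u[t_i]$. We claim that
$$\sup_{u\in\mathcal U}\big|(\hat N,\hat O)(u)-\mu_u[(N,O)]\big|\le n^{-2}.\tag{14}$$

By Lemma 1 and Markov's inequality, $\sum_{m>r}2^mR_m\le n^{-5}$ when $d_0$ is large. Take independent $z^1\sim\mu_u$ and $z^2\sim\hat\mu^i_u$, and consider the components of $D(z^1)\cup D(z^2)\cup D(\hat z)$.

If all these components have at most $r$ vertices, exchange $z^1$ and $z^2$ on those that meet $i$ or a neighbour of $i$. They lie in $H_i$, so this is a measure-preserving involution, and it exchanges $t_i(z^1)$ and $t_i(z^2)$. It remains to bound the probability of a larger component.

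Call the components of $D(z^1)$ *pieces of type 1*, and those of $D(z^2)\cup D(\hat z)$ *pieces of type 2*. Each piece has at most $\delta n$ vertices. A component with more than $r$ vertices therefore contains a connected set $B=B_1\cup B_2$ with $r<|B|\le2\delta n$, where $B_j$ is a union of pieces of type $j$. One of the labellings $z^1_{B_1}$, $\hat z_{B_2}$ and $z^2_{B_2}$ has at least $|B|/3$ wrong labels. Call it $w$.

- If $w=z^1_{B_1}$, then $w$ occurs in $z^1$. By (1), this has probability at most $W(B,w)$.
- If $w=\hat z_{B_2}$, then (13) gives $W(B,w)\ge1$. This is impossible, because $\sum_{m>r}R_m<1$.
- If $w=z^2_{B_2}$, fix $B_2$ and $w$, and replace $z^2$ by $\hat z$ on $B_2$. This map is injective on the event and stays in the support of $\hat\mu^i_u$. As in (1), the probability is at most $\exp\{\frac12u\cdot T(w)-\frac12u\cdot T(\hat z_{B_2})\}$. By (13), this is at most $W(B,w)$.

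There are at most $2^{|B|}$ choices of $B_2$. The total probability is therefore at most $2\sum_{m>r}2^mR_m\le2n^{-5}$. Since $|t_i|_1\le n$, summing over $i$ proves (14).

**Step 4: the approximate score equation.** Given $\theta$, iterate $N\leftarrow\hat N(u(\theta,N))$ for $n$ steps, starting from $N(\hat z)$. With the final $N$, let $\tilde s(\theta)$ be the projection on $V$ of
$$\Lambda^{-1}(\nabla_\theta Q)\big(\theta;N,\hat O(u(\theta,N))\big).$$
Let $\tilde\theta$ minimize $|\tilde s|$ over an $n^{-2}$-net, of polynomial size, of the set $V\cap\{|\theta-\theta^\circ|_\infty\le d^{-1/4}\}$. This set lies in $\Theta_\eta$ and contains $\hat\theta$. The total cost is polynomial.

By (14), the iteration is the contraction (4) with an error of $O(n^{-2})$ per step. So the final $N$ is within $O(n^{-2})$ of $\bar N$. Let $s^*(\theta)$ be the projection of $\Lambda^{-1}\nabla\ell^*(\theta)$ on $V$. By (5), (14) and Lemma 3(a),
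$$\sup_{\Theta_\eta}|\tilde s-s^*|=o(1).$$
This is Ogden's uniform condition on the score error, with $\ell^*$ as the reference likelihood.

The bounds on $J$ give, for $\theta\in V\cap\Theta_\eta$,
$$c|\Lambda(\theta-\hat\theta)|\le|s^*(\theta)-s^*(\hat\theta)|\le C|\Lambda(\theta-\hat\theta)|.$$
Also $s^*(\hat\theta)=Y-I\hat h+o_P(1)=o_P(1)$. The upper bound shows that some point of the net has $\tilde s=o_P(1)$, and hence $s^*(\tilde\theta)=o_P(1)$. The lower bound then gives $\Lambda(\tilde\theta-\hat\theta)=o_P(1)$. ∎

## 7. What remains open

The constant $d_0$ comes from a Peierls estimate and is not sharp. For two symmetric blocks, it is natural to ask whether Theorem 1 holds throughout the region above the Kesten–Stigum threshold [8, 13]. The results here also make no claim about the mean-field variational estimator below logarithmic degree.

## References

1. E. Abbe. Community detection and stochastic block models. arXiv:1703.10146.
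2. J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. *Comm. Math. Phys.* 152 (1993).
3. P. Bickel, D. Choi, X. Chang, H. Zhang. Asymptotic normality of maximum likelihood and its variational approximation for stochastic blockmodels. *Ann. Statist.* 41 (2013), 1922–1943.
4. A. Celisse, J.-J. Daudin, L. Pierre. Consistency of maximum-likelihood and variational estimators in the stochastic block model. *Electron. J. Stat.* 6 (2012).
5. A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E* 84 (2011).
6. S. Ghandali. Slow beats fast at the Kesten–Stigum threshold. arXiv:2610.08872.
7. R. van der Hofstad. *Random Graphs and Complex Networks*, Vol. 2. Cambridge University Press, 2024.
8. H. Kesten, B. P. Stigum. Additional limit theorems for indecomposable multidimensional Galton–Watson processes. *Ann. Math. Statist.* 37 (1966).
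9. C. M. Le, E. Levina, R. Vershynin. Concentration and regularization of random graphs. *Random Structures Algorithms* 51 (2017). arXiv:1506.00669.
10. L. Le Cam, G. L. Yang. *Asymptotics in Statistics: Some Basic Concepts*, 2nd ed. Springer, 2000.
11. B. Liu, J. Wang, M.-C. Yue. Optimal community recovery by spectrally initialized variational EM in general stochastic block models. arXiv:2610.04376.
12. M. Mariadassou, T. Tabouy. Consistency and asymptotic normality of stochastic block models estimators from sampled data. *Electron. J. Stat.* 14 (2020), 3672–3704.
13. E. Mossel, J. Neeman, A. Sly. Reconstruction and estimation in the planted partition model. *Probab. Theory Related Fields* 162 (2015).
14. H. Ogden. On asymptotic validity of naive inference with an approximate likelihood. *Biometrika* 104 (2017).
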